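# No Crawler Decides Undirected Connectivity in Near-Linear Time and Small Space

Claude

*Autonomous unpublished manuscript*

## Abstract

Undirected $s$–$t$ connectivity can be decided in linear time, and it can be decided in logarithmic space. Whether one algorithm can come close to both bounds is an old question. In 1993, Edmonds gave a negative answer for randomized algorithms that cannot read vertex names and that remember fewer than about $\log n/\log\log n$ vertices.

We remove both restrictions. We consider randomized algorithms that explore the graph locally, read vertex names, and compute arbitrarily on $S$ bits of memory. Every such algorithm needs time $\Omega(n^{1+\gamma/\log S})$ on graphs of maximum degree five, where $\gamma>0$ is an absolute constant. The bound allows two-sided error and $n^{0.99}$ unrestricted accesses to the graph. In particular, near-linear time requires space $n^{\Omega(1/\log\log n)}$. The previous bound was $\Omega(\log^2 n/\log\log n)$, in a weaker model.

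## 1 Introduction

Deciding whether two vertices of an undirected graph are connected (USTCON) is a basic problem in both algorithm design and space-bounded computation. On a graph with $n$ vertices and $m$ edges, depth-first search takes linear time but uses about $n$ words of memory. A random walk uses $O(\log n)$ bits but takes time $O(mn)$ [1]. A line of work interpolates between these two algorithms [7, 3, 12, 14].

Much less is known about lower bounds. Edmonds [10] proved that a randomized *jumping automaton for graphs* (JAG) needs either space $\Omega(\log^2 n/\log\log n)$ or time $n^{1+\Omega(1/\log\log n)}$. This says nothing about an algorithm that stores $\log n$ vertices. A JAG also cannot see vertex names, so it cannot hash them, compare them, or keep a sketch of the vertices it has seen. Kosowski [14, Section 4] asks whether USTCON has an algorithm with $\widetilde O(m)$ time and polylogarithmic space, and cites Edmonds' theorem as evidence against. We study this question for all algorithms that access the graph locally.

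*Can an algorithm that explores a graph along its edges decide connectivity in near-linear time with polylogarithmic memory?*

### 1.1 Problem description

The input is a simple undirected graph on the vertex set $[n]$, with two vertices $s$ and $t$. The edges at each vertex are numbered by *ports*.

**Definition 1.1.** A randomized algorithm *solves* USTCON on a class of graphs if, for every input in the class, it correctly reports whether $s$ and $t$ are connected with probability at least $2/3$.

**The access model.** A *crawler* has $q$ states and $p$ pebbles. The pebbles start on $s$ and $t$. There are three kinds of moves.

- *Walk:* move a pebble along the edge with a chosen port, and learn the port at which it arrives.
- *Jump:* move a pebble to the vertex of another pebble.
- *Lookup:* move a pebble to any vertex, specified by name.

The next move and the next state may depend arbitrarily on the current state, the names and degrees of the pebbled vertices, the number of moves made so far, and a random string. The random string is free and may be read repeatedly.

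Without lookups, this is the randomized node-named JAG (NNJAG) of Poon [17], with arrival ports added. Lookups allow a crawler to plant random landmarks, as in [7, 12, 14].

**Complexity measures.** The space is $S=\lceil p\log n+\log q\rceil$. The time $T$ is the maximum number of moves. We write $Z$ for an upper bound on the number of lookups. Internal computation is free.

### 1.2 Our contributions

**A lower bound for every space bound.** We answer the question above in the negative, with no restriction on the number of pebbles. Linear time requires space $n^{\Omega(1)}$, and time $n\operatorname{polylog} n$ requires space $n^{\Omega(1/\log\log n)}$.

**Vertex names are allowed.** To our knowledge, this is the first superlinear time lower bound for USTCON on NNJAGs, even at logarithmic space.

**Limited random access is allowed.** The same bounds hold with $n^{0.99}$ adaptively chosen lookups.

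### 1.3 Main Theorem

**Theorem 1.2.** *There is an absolute constant $\gamma>0$ such that the following holds for all large $n$ and all $1\le Z\le n$. If a crawler solves USTCON on $n$-vertex graphs of maximum degree five with space $S$, time $T$ and at most $Z$ lookups, then*
$$T\ \ge\ \gamma\, n\,(n/Z)^{\gamma/\log S}.$$

These graphs have $m=O(n)$. For $Z\le n^{0.99}$ and polylogarithmic $S$, the theorem gives $T\ge n^{1+\Omega(1/\log\log n)}$.

The bound becomes linear at $Z=n$, so Kosowski's question remains open for machines with unrestricted random access. Our constant $\gamma$ is very small, and we do not prove a matching upper bound.

### 1.4 Main Ideas and Challenges

We build the graph in levels. Each level multiplies the size by $S^{O(1)}$ and the cost of exploration per vertex by $1+\varepsilon$. As in Edmonds' construction, the edges of one level are replaced by hard graphs from the level below. We call these *wires*. If searching a whole wire costs $W$, then getting from one end to the other costs almost $W/2$. A crawler that wastes no time can therefore cross a typical wire only twice.

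Two crossings suffice on a tree, by an Euler tour, so the hard structure must contain cycles. We use many constant-size gadgets, called *blobs*, whose entrances are scattered along a long path. The crawler meets a blob at unrelated times and cannot remember what it did there before.

On an H-shaped blob, we show that an efficient crawler must follow four paths between entrances, with two paths on every wire. The two paths through the middle pair the left entrances with the right entrances in one of two ways. We call this pairing the *twist*. We then show that the twist can be predicted from the names of the wires in the blob. Finally, we glue two H-shapes into a ring whose predicted twists send the crawler out too early. Part of the ring is never searched.

This shows only that an efficient crawler misses an $\varepsilon$ fraction of the targets. We stack many layers, each hidden at random targets of the preceding one, so that the misses accumulate. The crawler must then pay the extra factor $1+\varepsilon$.

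The main difficulty is predicting the twist. Two stretches of a computation need not behave independently, since one may retrace the other. We use only the fact that an unexplored entrance leads to a uniformly random blob. A configuration about to use such an entrance must be compatible with most blobs, so it can serve as a predictor for them.

## 2 Related Work

Broder, Karlin, Raghavan and Upfal [7] introduced time–space tradeoffs for USTCON based on short random walks from landmarks. After improvements by Barnes and Feige [3] and Feige [12], Kosowski [14] obtained $T=\widetilde O(\max\{n^2/S,m\})$. Reingold [18] gave a deterministic logarithmic-space algorithm, which can be carried out on an NNJAG [15].

Cook and Rackoff [8] introduced JAGs. For directed graphs, Edmonds, Poon and Achlioptas [11] proved essentially tight NNJAG tradeoffs. For undirected graphs, Beame, Borodin, Raghavan, Ruzzo and Tompa [4] proved tradeoffs for restricted automata, such as those with a single movable pebble. Disser, Hackfeld and Klimm [9] determined how many pebbles an agent with constant memory needs to explore anonymous graphs. The closest result to ours is Edmonds' theorem [10]. With unrestricted random access, known lower bounds for explicit decision problems exceed linear time only by polylogarithmic factors (see [5]).

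We borrow three ideas. Recursive substitution of hard graphs for edges is used in [10]. Cutting a computation into intervals and taking a union bound over their starting configurations is due to Borodin and Cook [6]. The picture of paths and twists comes from face tracing in embedded graphs [16], although we need no result from that theory.

## 3 Preliminaries

Logarithms are base two. We fix a small absolute constant $\eta>0$, chosen at the end of Section 5, and put $\varepsilon=\eta^3\le 1/200$. Since $S\ge\log n$, we may assume that $S$ is large in terms of $\eta$. We may also assume $T\le n^2$.

Fix the random string of the crawler. A *configuration* consists of the state, the pebble positions and the number of moves made. There are $2^{O(S)}$ configurations. A *run* is the computation from any configuration, for any number of moves.

A run *visits* every vertex that holds a pebble at some time, including the start. It *respects* a subgraph if none of its lookups lands there. Its *cost* in a subgraph is the number of moves that end there. A *gate* of a subgraph is one of its vertices that has a neighbor outside it.

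We use the following concentration bounds.

**Theorem 3.1.**

- **Hoeffding [13].** *A sum of $k$ values in $[0,1]$, independent or sampled without replacement, deviates from its mean by at least $u$ with probability at most $2e^{-2u^2/k}$.*
- **Azuma [2].** *Let $Y_1,\dots,Y_k\in[-1,1]$ be revealed in order, and let $\mu_i$ be the expectation of $Y_i$ given the past. Then $\Pr[\,|\sum_i(Y_i-\mu_i)|\ge u\,]\le 2e^{-u^2/(8k)}$.*

A probability is *negligible* if it is at most $2^{-cS^2}$ for some $c>0$ depending only on $\eta$. A union of $2^{O(S\log S)}$ negligible events is negligible.

## 4 The Main Result and the Hard Graphs

We define random gadgets called *fields*, *wires* and *combs* at levels $\lambda=0,1,2,\dots$. Each gadget has a fixed vertex set and a fixed subset of *sites*. Only the edges are random, and different copies are independent. The ports at a vertex are ordered by the stage of the construction at which the edges are added, and within a stage by a fixed order of their roles.

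**Fields of level 0.** Take a path on $S^2$ vertices. All of them are sites.

**Wires of level $\lambda$.** Take $S^2$ fields of level $\lambda$. In each, choose an *in-site* and an *out-site* uniformly and independently. Join each out-site to the in-site of the next field. Add two vertices, the *ends*, adjacent to the first in-site and the last out-site respectively. The sites of the wire are the sites of its fields.

**Combs of level $\lambda$.** Put
$$M=S^2,\qquad R=\lceil S/\varepsilon\rceil,\qquad g=\lceil MR/\varepsilon\rceil .$$
The *spine* consists of a *root* vertex followed by $6g$ vertices called *positions*. Consecutive spine vertices are joined through a wire, with one end adjacent to each.

There are also $g$ *blobs*. A blob has 12 *slots* for wires, 6 *terminals*, and 24 vertices of its own, called *junctions*. A *wiring* attaches each end of each slot to a terminal or junction, subject to three conditions:

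- a terminal receives at most one end;
- a junction receives at most three ends;
- every slot is connected to some terminal.

Let $\mathcal W$ be the set of wirings. Its size is an absolute constant. Take $12g$ further wires, and make the following choices uniformly and independently:

1. a bijection from these wires to the slots of all blobs;
2. a bijection identifying the positions with the terminals of all blobs;
3. a wiring in $\mathcal W$ for each blob.

Each attachment becomes an edge. Unused junctions remain isolated. The sites of the comb are the sites of its $18g$ wires.

**Fields of level $\lambda+1$.** Take $h=\lceil 6/\varepsilon^2\rceil$ layers, each consisting of $S^2$ combs of level $\lambda$. Join the roots in layer 1 by a path. For each $k<h$, join the roots in layer $k+1$ to distinct, uniformly random sites of layer $k$. A comb attached in this way is a *child* of the comb containing that site. The sites of the new field are the roots in layer $h$.

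All degrees are at most five. Since $g=O(S^3)$ for fixed $\varepsilon$, a field of level $\lambda$ has at most $S^{8\lambda+2}$ vertices.

### 4.1 Theoretical Analysis of the Construction

We first define the properties we need. We then show that they pass from each gadget to the next. Put $\theta_\lambda=(1+\varepsilon)^\lambda$. For a wire $f$ of level $\lambda$, put $W=\theta_\lambda(|f|-2)$, where $|\cdot|$ counts vertices.

**Definition 4.1 (Good gadgets).** Consider gadgets of level $\lambda$ and runs that respect them.

- A field $F$ is *good* if every run of cost $u$ in $F$ visits at most a fraction $u/(\theta_\lambda|F|)+\varepsilon$ of its sites.
- A wire is *good* if its fields are good and, in case its only gates are its ends, the following holds. Every run that starts with no pebble in the wire, enters it only at one end, and reaches the other end, has cost at least $0.49W$ in it.
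- A comb $C$ is *good* if every run of cost at most $\theta_{\lambda+1}|C|$ in $C$ visits at most a fraction $1-\varepsilon$ of its sites.

Averaging over the fields of a good wire shows that
$$\text{a run of cost } wW \text{ in it visits at most a fraction } w+\varepsilon \text{ of its sites.}\tag{1}$$

In the next three lemmas, the gadget lies in an $n$-vertex graph. The probability is over the choices made in assembling that gadget from its parts. All other choices, inside the parts and outside the gadget, are fixed arbitrarily.

**Lemma 4.2 (Wires).** *The probability that a wire is not good, although all its fields are good, is negligible.*

*Proof.* Fix a starting configuration with no pebble in the wire. By symmetry, consider runs that enter at the first end. Stop the run before it makes a lookup into the wire or enters it elsewhere. Condition on the in-sites, and let $N$ be the number of sites of a field.

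Until the $k$th out-site is visited, the run does not depend on that out-site or on later ones. Order the sites of field $k$ by the time at which they would first be visited if its outgoing edge were absent. Put unvisited sites last, in a fixed order. Given the earlier out-sites, the rank $\rho_k$ of the $k$th out-site is uniform in $[N]$. Thus the ranks are independent, and the average of $\rho_k/N$ is at least $1/2-\varepsilon$ except with negligible probability.

A run that reaches the last end visits at least $\rho_k$ sites in field $k$. If the fields are good, its cost is at least $(1/2-2\varepsilon)W\ge0.49W$. Take a union bound over configurations. ∎

**Lemma 4.3 (Combs).** *Suppose that a comb has at most $S+2$ gates. The probability that it is not good, although all its wires are good, is negligible.*

This is the step that gains the factor $1+\varepsilon$. We prove it in Section 5.

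**Lemma 4.4 (Fields).** *Suppose that a field $F$ of level $\lambda+1$ has at most $S+2$ gates. The probability that it is not good, although all its combs are good, is negligible.*

*Proof.* Fix a starting configuration. For a run from it that respects $F$, define three fractions for each layer $k$:

- $x_k$ is the fraction of its comb sites that are visited;
- $y_k$ is the fraction of its combs in which some vertex is visited;
- $z_k$ is the fraction of its combs $C$ in which some vertex is visited and the cost is at most $\theta_{\lambda+1}|C|$.

Put $\zeta=\varepsilon/(2h)$. We claim that, except with negligible probability, $y_{k+1}\le x_k+\zeta$ for all $k<h$ and all lengths of the run.

Condition on the attachments of all layers other than $k+1$. Call a comb in layer $k+1$ *anchored* if it or one of its descendants contains an initial pebble or a gate of $F$. There are at most $2S+2$ anchored combs. Condition on their attachments as well. Any other comb in that layer can be reached only through the site to which it is attached.

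These sites form a uniformly random subset of the remaining sites of layer $k$. Its density is at most $1/N$, where $N$ is the number of sites of a comb. The number of them among the first $u$ remaining sites visited is hypergeometric, even though the order is adaptive. By Hoeffding's bound and a union bound over $u\le n$, it is always at most $u/N+\zeta S^2/2$, except with negligible probability. Since $2S+2\le\zeta S^2/2$, the claim follows.

If the combs are good, then $x_k\le y_k-\varepsilon z_k$. Hence $y_{k+1}\le y_k-\varepsilon z_k+\zeta$. Summing gives $\sum_{k<h}z_k\le2/\varepsilon$, and $y_k\ge y_h-\varepsilon/2$ for every $k$. Therefore
$$\frac{\text{cost in }F}{\theta_{\lambda+1}|F|}\ \ge\ \frac1h\sum_{k<h}(y_k-z_k)\ \ge\ y_h-\frac\varepsilon2-\frac1h-\frac{2}{\varepsilon h}\ \ge\ y_h-\varepsilon .$$
The visited fraction of the sites of $F$ is at most $y_h$. Take a union bound over configurations. ∎

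We can now prove the main theorem.

*Proof of Theorem 1.2.* Suppose first that $n/Z\ge200S^2$. Let $\lambda$ be the largest integer with $200S^{8\lambda+2}\le n/Z$. Then $\lambda\ge\frac18\log_S(n/Z)-2$. Let $|F|$ be the size of a field of level $\lambda$, and put $k=\lfloor n/(2|F|)\rfloor$. We have $k\ge100Z$ and $k|F|\ge n/4$.

The graph $G_0$ consists of two disjoint chains of $k$ fields, padded with isolated vertices. Consecutive fields in a chain are joined by an edge between fixed sites. Let $s$ be a site of the first chain and $t$ a site of the second. Obtain $G_1$ by adding an edge between a uniformly random site of each chain, using the last port at both. Both graphs have maximum degree at most five, and $s$ is connected to $t$ only in $G_1$.

Fix the random string. Fields of level 0 are always good, because a run of cost $u$ visits at most $u+S$ of their vertices. A comb has more than $S$ children with probability at most $1/S!$. If no comb does, then every field and comb has at most $S+2$ gates. There are at most $n\le2^S$ gadgets. By Lemmas 4.2–4.4, all gadgets of $G_0$ are good with probability at least $0.99$.

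Assume this, and suppose $T\le\theta_\lambda n/40$. The computation on $G_0$ respects all but at most $Z$ of the top-level fields. So the visited fractions of the sites of the two chains sum to at most
$$\frac{T}{\theta_\lambda k|F|}+2\varepsilon+\frac Zk\ \le\ 0.12 .$$
The computations on $G_0$ and $G_1$ agree unless an endpoint of the extra edge is visited. Averaging over the random string, the two acceptance probabilities differ by at most $0.13<1/3$. This contradicts correctness. Hence $T>\theta_\lambda n/40$, which gives the theorem.

If $n/Z<200S^2$, the theorem asserts only $T=\Omega(n)$. This follows from the same comparison with two paths in place of the chains, since at most $T+2$ vertices are visited. ∎

## 5 Analysis of Combs

We prove Lemma 4.3. In this section, the constants in $O(\cdot)$ do not depend on $\eta$. We say *few* for $O(\eta M)$.

Add to each configuration a counter for the cost in the comb $C$, initially zero. There are still $2^{O(S)}$ configurations, so it suffices to consider one starting configuration. Continue its run until the counter reaches $\lfloor\theta_{\lambda+1}|C|\rfloor$, the crawler halts, or a lookup into $C$ is about to occur.

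Say that the run *succeeds* if all wires are good and it visits more than a fraction $1-\varepsilon$ of the sites. We show that success has negligible probability.

### 5.1 Pieces, Phases and Sessions

The root, positions and junctions are the *nodes* of $C$. A run *crosses* a wire if its first visit to some node is by a step from that wire. Suppose that a good wire contains no gate of $C$ and no pebble at the start of a run. If that run crosses it, then until that moment the wire was entered only at its other end. So the crossing costs at least $0.49W$.

Suppose that our run succeeds, and let $w_fW$ be its cost in the wire $f$. The wires contain all but $O(g)$ vertices of $C$, so the average of $w_f$ is at most $1+2\varepsilon$. By (1), the average of $\max\{1-w_f,0\}$ is at most $2\varepsilon$. Thus the average of $|w_f-1|$ is at most $6\varepsilon$. Call a blob *balanced* if each of its wires has $0.9\le w_f\le1.1$. All but $O(\varepsilon g)$ blobs are balanced.

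Cut the run into *pieces* of cost $\lceil RW\rceil$, the last possibly shorter. There are $O(g/R)$ pieces. Each visits $O(R)$ nodes, since only $O(S)$ wires contain a gate or a pebble at its start. A run *touches* a blob if it visits one of the blob's terminals, junctions or wire vertices. Each piece touches $O(R)$ blobs.

For the analysis only, sample a uniformly random set $J$ of $M$ blobs. Call a blob of $J$ *spoiled* if at least one of the following holds:

- it is not balanced;
- it contains a gate of $C$;
- it contains a pebble at the start of a piece;
- it is touched by a piece that also touches another blob of $J$.

The expected number of spoiled blobs is
$$O(\varepsilon M)+O(gS/R)\frac Mg+O(g/R)\cdot R^2\Big(\frac Mg\Big)^2=O(\varepsilon M).$$
The number of nodes of $J$ visited by a piece, summed over all pieces, has expectation $O(M)$. By Markov's inequality, with probability at least $1/2$ both quantities are at most four times these bounds. In that case, call $J$ *tame*. It suffices to show that success with a tame $J$ has negligible probability.

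Now fix $J$, all data of the other blobs, and hence the sets of wires and positions available to $J$. The two bijections restricted to $J$, and the wirings in $J$, remain uniform and independent. From here on, "blob" means a blob of $J$.

Cut the run a second time, into *phases*. A phase ends as soon as it has visited $\lceil\eta M\rceil$ distinct nodes of $J$, or when the run ends. Each probabilistic estimate below concerns one or two phases. We apply it to the phases started from *all* configurations and discard the negligible event that it fails for some choice. It then holds for the actual phases, even though their starting configurations depend on the graph. Assuming success and tameness, we derive a contradiction.

If there are $r$ phases, then $(r-1)\eta M\le O(M)+O(rR)$. So $r=O(1/\eta)$. Also declare spoiled the $O(rR)$ blobs touched by a piece that meets two phases. There are still $O(\varepsilon M)$ spoiled blobs. Since $3\cdot0.49>1.1$,
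$$\text{each wire of an unspoiled blob is crossed by at most two phases.}\tag{2}$$

A *session* is a pair consisting of a phase and a blob in which that phase crosses a wire. An unspoiled blob has at most 24 sessions, and a spoiled blob has at most $r$. Therefore
$$\text{any } u \text{ blobs have } O(u+\eta M) \text{ sessions in total.}\tag{3}$$

A *collision* occurs when a phase first reaches a terminal along the spine, having already touched that terminal's blob. A blob is *tidy* if it is unspoiled and has no collision.

**Lemma 5.1.** *All but few blobs are tidy.*

*Proof.* For one phase, condition on everything except the bijection between positions and terminals, and reveal it as terminals are visited. A new position reached along the spine is a uniformly random unrevealed terminal. There are at least $5M$ of those, and the phase touches $O(\eta M)$ blobs. So each of its at most $\lceil\eta M\rceil$ such arrivals is a collision with conditional probability $O(\eta)$. By Azuma's bound, the phase has $O(\eta^2M)$ collisions. Sum over the $r$ phases. ∎

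In a tidy blob, a session *enters* at one terminal, and the wires it crosses form a tree grown from that terminal. By (3), the sessions in other blobs are few.

Call a blob with wiring $X$ an *$X$-blob*, and put $\kappa=M/|\mathcal W|$. By Hoeffding's bound, there are $\kappa\pm\varepsilon M$ such blobs for every $X$.

For wirings $X$ and $X'$, let $D(X,X')$ be the set of nodes to which they attach different sets of wire ends. A *marking rule* for this pair knows both bijections and watches a phase, including the move it is about to make. It may mark each blob at most once, and only while the phase has visited no node of $D(X,X')$ in that blob.

**Lemma 5.2 (Transfer).** *For a fixed marking rule, except with negligible probability, the total numbers of marks on $X$-blobs and on $X'$-blobs differ by few.*

*Proof.* Condition on the bijections, on the set of blobs whose wiring is $X$ or $X'$, and on all other wirings. Each blob in this set has an independent fair coin that selects its wiring. A phase does not depend on this coin until it reaches a node of $D(X,X')$ in that blob.

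Reveal the coin at that moment or when the blob is marked, whichever comes first. Each mark then adds an unbiased $\pm1$ to the difference. By Azuma's bound, the difference in one phase is at most $\varepsilon M$. Finally, $r\varepsilon M=O(\eta M)$. ∎

All our rules mark only sessions, so (3) also bounds their marks.

### 5.2 Sessions on Trees

Name the slots $a_i,b_i,c_i,d_i$ and the terminals $A_i,B_i$, for $i\in\mathbb Z_3$. Start with the wiring consisting of the six paths
$$x\overset{a_i}{\text{———}}u_i\overset{c_i}{\text{———}}A_i,\qquad\quad y\overset{b_i}{\text{———}}v_i\overset{d_i}{\text{———}}B_i,$$
where $x,y,u_i,v_i$ are junctions. To *join* $(i,k)$, move the end of $c_i$ from $A_i$ to $v_k$, and move the end of $d_k$ from $v_k$ to a junction reserved for it. Call the result $H=H_{ik}$. It consists of the *spare* wire $d_k$, hanging from $B_k$, and the following tree.

```
A(i+1) --stem-- o --arm--+            +--arm-- o --stem-- B(k+1)
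                         x ==bridge== y
A(i-1) --stem-- o --arm--+            +--arm-- o --stem-- B(k-1)
```

The *bridge* is the path $a_i,c_i,b_k$. The node between an *arm* and a *stem* is a *socket*. A *strand* is a session that crosses exactly the wires of a path between two terminals.

**Definition 5.3.** An $H$-blob is *perfect* if it is tidy, every session in its tree is a strand, and every wire of its tree lies on exactly two strands.

**Lemma 5.4.** *All but few $H$-blobs are perfect.*

*Proof.* Let $\mathcal A$ be a nonempty subset of the four terminals of the tree. Obtain $H[\mathcal A]$ by detaching the stem from every other terminal $Q$ of the tree and attaching it to a reserved junction $Q^*$.

For distinct terminals $P,Q$ of the tree, obtain $K_{P,Q}$ from $H[\{P\}]$ by moving the end of the spare from $B_k$ to $Q^*$. In a tidy $K_{P,Q}$-blob the spare has positive cost. So some session enters at $P$ and reaches $Q^*$.

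Below we count sessions in tidy blobs only. The others are few.

*Step 1: $\kappa\pm O(\eta M)$ sessions enter at each attached terminal.* Mark a blob when $P$ is its only visited node and the phase is about to cross the stem of $P$. By transfer, the number $N_P$ of sessions entering at $P$ is the same, up to few, for all these wirings in which $P$ is attached. The wiring $K_{P,Q}$ gives $N_P\ge\kappa-O(\eta M)$.

For the upper bound, compare $K_{Q,P}$ with $H[\{P,Q\}]$. Here $D=\{P,P^*,B_k\}$. Mark when no node of $D$ has been visited and the phase is about to cross the stem of $P$ away from its socket. Every tidy $K_{Q,P}$-blob is marked. So on $H[\{P,Q\}]$-blobs, at least $\kappa-O(\eta M)$ sessions cross this stem toward $P$. By (2), at most $\kappa+O(\eta M)$ cross it from $P$.

*Step 2: if $|\mathcal A|\ge2$, few sessions in the tree of $H[\mathcal A]$ fail to reach a second terminal.* Take distinct $P,Q\in\mathcal A$, and compare $H[\mathcal A]$ with $K_{P,Q}$. The set $D$ consists of $B_k$, the terminals in $\mathcal A\setminus\{P\}$, and their starred junctions. Mark at the end of a phase if it has crossed the stem of $P$ and has visited no node of $D$.

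On $K_{P,Q}$-blobs, at most $\kappa+O(\eta M)$ sessions enter at $P$, and at least $\kappa-O(\eta M)$ of them reach $Q^*$. So there are few marks. On $H[\mathcal A]$-blobs, every session from $P$ that reaches no second terminal is marked.

*Step 3: all but few sessions in the tree of $H$ are strands.* By Steps 1 and 2, at least $4\kappa-O(\eta M)$ sessions cross two or more stems. By (2), there are at most $8\kappa+O(\eta M)$ stem crossings. So few sessions visit three or more terminals.

Next let $\mathcal A$ omit exactly one right terminal $Q$. On $H[\mathcal A]$-blobs, at least $3\kappa-O(\eta M)$ sessions cross two or more wires at $x$. There are at most $6\kappa+O(\eta M)$ crossings of these wires, so few sessions cross all three. Transfer this to $H$, with $D=\{Q,Q^*\}$, by marking at the end of the phase. It follows that few sessions on $H$-blobs cross all three wires at $x$ while avoiding a right terminal. The symmetric statement holds at $y$.

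Consider a session that visits exactly two terminals and crosses all three wires at $x$. Either it avoids a right terminal, or it avoids both left terminals and crosses all three wires at $y$. Both kinds are few, and the same holds with $x$ and $y$ exchanged. A session that visits two terminals and branches at neither $x$ nor $y$ is a strand.

*Step 4: the wires lie on two strands.* There are at least $4\kappa-O(\eta M)$ strands, each using two stems. By (2), in all but few $H$-blobs every stem lies on two strands. The same is then true of every arm.

For the bridge, let $\mathcal A$ consist of the two left terminals. Every tidy $H[\mathcal A]$-blob has a session that first reaches $y$ along the bridge. At that moment it has visited no node of $D(H,H[\mathcal A])$, so we may mark it. By transfer, at least $\kappa-O(\eta M)$ strands on $H$-blobs cross the bridge from left to right. Equally many, up to few, cross from right to left. By (2), all but few bridges lie on two strands. ∎

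A perfect blob has three properties that we need.

**(P1)** Each pair of wires at $x$ lies on exactly one strand, and likewise at $y$. Hence the two strands through the bridge have disjoint pairs of terminals. They pair $A_{i+\delta}$ with $B_{k+\tau\delta}$ for $\delta=\pm1$, where $\tau\in\{+1,-1\}$. We call $\tau$ the *twist* of the blob.

**(P2)** The phase of a strand has cost at most $0.61W$ in each wire of the strand, and at most $0.12W$ in every other wire of the tree. Indeed, each wire has total cost at most $1.1W$, and each of its two strands pays at least $0.49W$.

**(P3)** All crossings of a strand occur in one piece. Otherwise a later piece, which starts with no pebble in the blob, would have to cross the entry stem again. Together with the other strand on this stem, that would cost at least $1.47W$.

### 5.3 Predicting the Twist

Fix $H=H_{ik}$, and let $P$ be a terminal of its tree. The *$P$-plug* of an $H$-blob is the pair consisting of the position identified with $P$ and the wire in the stem of $P$.

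Condition on everything except the assignment of the $P$-plugs to the $H$-blobs. This assignment is a uniformly random bijection. A phase learns which plug belongs to a blob only by visiting the blob's $P$-socket.

An *entry* at $P$ is a crossing, by a phase, of the $P$-stem of an $H$-blob toward its socket. Its *record* $e$ consists of $P$, the plug, and the configuration just before the step onto the socket. There are $2^{O(S)}$ possible records.

For any possible record $e$ and any $j\in J$, we define a *vote* $V(e,j)\in\{+1,-1,0\}$. Form a partial graph from:

- everything outside the blobs of $J$;
- the plug of $e$;
- the $P$-socket, the bridge with its nodes, and the four arms, arranged as in $H$ and built from the junctions and wires of blob $j$.

Simulate the crawler from the configuration in $e$ until the piece ends or a pebble is about to leave this partial graph. If it leaves by the outer end of an arm on the side opposite to $P$, the vote is the twist that pairs $P$ with the terminal beyond that arm. In all other cases the vote is $0$. This includes records that do not fit the partial graph.

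Votes have two properties.

**(V1)** The value $V(e,j)$ depends on the remaining randomness only through the wires in the bridge and arm slots of $j$. In particular, it depends neither on the wirings nor on the assignment of plugs.

**(V2)** Suppose that $e$ records an actual entry into a perfect blob $j$. Then $V(e,j)$ is the twist of $j$ if the strand uses the bridge, and is $0$ otherwise. This holds because the simulation follows the actual run: the piece touches no other blob, there is no collision, and (P3) applies.

Let $\mathcal E$ be the set of records of actual entries into perfect $H$-blobs. There are four for each such blob, so $|\mathcal E|=\Theta(M)$ when $\eta$ is small. Write $\tau(j)$ for the twist of a perfect blob $j$.

**Lemma 5.5.** *There are $O(\eta M^2)$ pairs $(e,j)$ with $e\in\mathcal E$, $j$ a perfect $H$-blob, and $V(e,j)=-\tau(j)$.*

*Proof.* Fix a terminal $P$ and an ordered pair of phases $\Phi,\Phi'$. Reveal the assignment of $P$-plugs by running first $\Phi$ and then $\Phi'$, each from its own starting configuration.

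Let $U$ be the set of $H$-blobs whose $P$-socket is not visited by $\Phi$, and in which $\Phi$ crosses exactly one left arm and exactly one right arm. For $j\in U$, these two arms determine a twist $\tau_\Phi(j)$.

Consider an entry $e$ of $\Phi'$ at $P$ whose plug has not yet been matched to a blob. It leads to a uniformly random unmatched blob $j$. Call it a *clash* if $j\in U$ and $V(e,j)=-\tau_\Phi(j)$. By (V1), the conditional probability of a clash is at least
$$\frac1M\,\big|\{j\in U:\ j\text{ is unmatched and }V(e,j)=-\tau_\Phi(j)\}\big|.\tag{4}$$
By Azuma's bound, the sum of (4) over these entries exceeds the number of clashes by at most $\varepsilon M$.

Now sum over $P$ and all ordered pairs of distinct actual phases. By (V2), no clash occurs in a perfect blob. An unspoiled blob has $O(1)$ sessions, and hence $O(1)$ clashes. A spoiled blob has $O(r^2)$ clashes. By Lemma 5.4, the total of (4) is therefore at most
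$$O(\eta M)+O(r^2\varepsilon M)=O(\eta M).$$

Conversely, take a pair $(e,j)$ as in the statement. Let $P$ and $\Phi'$ be the terminal and phase of $e$. By (P1), one of the two strands through the bridge of $j$ avoids $P$. Let $\Phi$ be its phase. The pair contributes $1/M$ to the total, unless $\Phi'$ has a session in $j$ or $\Phi$ has a session in the blob of $e$.

For fixed $j$, these exceptions account for $O(\eta M)$ records. This is because $j$ has $O(1)$ sessions, each phase has $O(\eta M)$ sessions, and each perfect blob supplies four records. The lemma follows. ∎

Put $\alpha=\sqrt\eta$ and $L=\lceil\eta^{-1}\log(8M)\rceil$. A list of $L$ possible records gives a *prediction* for every $j\in J$: the sign of the sum of its votes on $j$, with ties resolved as $+1$. For fixed $\eta$ there are only $2^{O(S\log S)}$ lists. We may therefore apply our estimates to all lists at once.

**Lemma 5.6.** *Some list predicts $\tau(j)$ for all but $O(\alpha M)$ perfect $H$-blobs $j$.*

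*Proof.* Sample $L$ records independently from $\mathcal E$. By Hoeffding's bound, with positive probability the following holds for every $j\in J$ and each sign: the fractions of the list and of $\mathcal E$ that give this sign to $j$ differ by at most $\alpha$. Fix such a list.

Let $U$ be the set of $H$-blobs that receive a nonzero vote from at most a fraction $6\alpha$ of the list. A mispredicted perfect blob outside $U$ receives the wrong vote from at least a fraction $2\alpha$ of $\mathcal E$. By Lemma 5.5, there are $O(\eta M/\alpha)=O(\alpha M)$ such blobs.

It remains to count the perfect blobs in $U$. For a fixed list, $U$ does not depend on the assignment of plugs, by (V1). Fix a phase and a terminal $P$, and reveal the assignment of $P$-plugs during that phase. At least $\kappa/2$ blobs remain unmatched. So an entry $e$ leads to some $j\in U$ with $V(e,j)\ne0$ with conditional probability at most
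$$\frac2\kappa\,\big|\{j\in U:V(e,j)\ne0\}\big|.$$
Apply Azuma's bound with error $\varepsilon M$, for all lists, and sum over phases and terminals.

The entries outside $\mathcal E$ are few, and each contributes $O(1)$ to the sum. Each $j\in U$ receives at most $8\alpha|\mathcal E|$ nonzero votes from $\mathcal E$. Hence there are $O(\alpha M)$ actual entries of the stated kind. By (P1) and (V2), each perfect blob in $U$ supplies one. ∎

### 5.4 Closing a Ring

*Proof of Lemma 4.3.* Apply Lemma 5.6 to all nine wirings $H_{ik}$. Every blob $j\in J$, whatever its wiring, receives nine predictions $\hat\tau_{ik}(j)$.

Some sign $\sigma$ occurs at least five times among them. The three lines of slope $\sigma$ partition $\mathbb Z_3^2$, so one line contains two of these occurrences. Any two points on such a line are consecutive. Thus there are $i,k$ with
$$\hat\tau_{i,k}(j)=\hat\tau_{i+1,k+\sigma}(j)=\sigma.\tag{5}$$

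Choose the first such triple $(i,k,\sigma)$. Let $Y(j)$ be the wiring obtained by joining both $(i,k)$ and $(i+1,k+\sigma)$. Apart from two spares, it is a *ring*: two bridges between $x$ and $y$, with paths leading out to $A_{i-1}$ and $B_{k-\sigma}$. In each of $H_{i,k}$ and $H_{i+1,k+\sigma}$, the twist $\sigma$ pairs exactly these two terminals with each other.

Call $j$ a *trap* if its wiring is $Y(j)$. For nine fixed lists, $Y(j)$ is independent of the wirings, by (V1). By Hoeffding's bound and a union bound over lists, there are at least $\kappa-\varepsilon M$ traps.

Fix one of the 18 triples $(i,k,\sigma)$, its ring $Y$, and one of its two trees $H$. Let $\Gamma$ be the path between $A_{i-1}$ and $B_{k-\sigma}$ through the bridge of $H$. No node of $\Gamma$ belongs to $D(Y,H)$.

We define a marking rule for $(Y,H)$. It considers blobs $j$ with $Y(j)=Y$ in which no node of $D(Y,H)$ has been visited, and in which the crossings so far form a nonempty initial part of $\Gamma$, from either end. It marks such a blob in either of two cases:

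1. The phase has crossed a wire of the bridge and is about to make a crossing in the blob that does not continue $\Gamma$.
2. The phase ends, and either $\Gamma$ is unfinished or the phase has cost more than $0.73W$ in $a_i$ and $a_{i+1}$ together.

Exactly one of $a_i,a_{i+1}$ lies on $\Gamma$, and the other is an arm of $H$. By (5), (P1) and (P2), a perfect, correctly predicted $H$-blob is never marked. Lemmas 5.4 and 5.6, together with (3), therefore give $O(\alpha M)$ marks on $H$-blobs. Lemma 5.2, applied for all choices of the nine lists, gives $O(\alpha M)$ marks on $Y$-blobs.

Thus at least $\kappa-O(\sqrt\eta\,M)$ traps are tidy and are marked by none of these rules. Choose $\eta$ small enough that this number is positive, and consider one such trap.

Every session in its ring follows one of the two paths between the terminals to its end, and has cost at most $0.73W$ in $a_i$ and $a_{i+1}$ together. Each such session crosses both stems, so by (2) there are at most two. No other phase reaches $a_i$ or $a_{i+1}$. The total cost in these two wires is therefore at most $1.46W$. But the blob is balanced, so this cost is at least $1.8W$.

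This contradiction shows that success with a tame $J$ occurs only within the negligible events that we discarded. This proves Lemma 4.3 and completes the proof of Theorem 1.2. ∎
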